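\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{con}{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\dist}{{\mathrm{dist}}}
\newcommand{\area}{{\mathrm{area}}}
\newcommand{\len}{{\mathrm{length}}}
\newcommand{\Per}{{\mathrm{Per}}}

\title{On Arnold's conjecture for closed magnetic geodesics:\\ at most one exceptional energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A positive function $f$ on a closed oriented Riemannian surface defines a magnetic flow, whose periodic orbits of speed $1/\lambda$ are the closed curves with geodesic curvature $\lambda f$. They are the closed characteristics of an odd-symplectic form. When this form is close to a Zoll one, they exist by perturbation theory. For an arbitrary metric they were known to exist for almost every $\lambda$.

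We prove that, on every surface with non-zero Euler characteristic, they exist for all $\lambda>0$ with at most one exception. The horocycle flow shows that an exception can occur.

On the two-sphere we find two periodic orbits. In particular, every Riemannian two-sphere carries two closed curves of constant geodesic curvature $\lambda$ for all $\lambda>0$ but at most one. This establishes a conjecture of Arnold up to a single value of the curvature, with no assumption on the metric.
\end{abstract}

\tableofcontents

\section{Introduction}
This article is about the existence of closed magnetic geodesics at a prescribed energy. We first recall how the question arises in odd-symplectic systolic geometry and what is known about it. Throughout, $(M,g)$ is a connected oriented closed Riemannian surface and $f:M\to(0,\infty)$ is a smooth function.

\subsection{Two regimes for magnetic flows}
An \textbf{$f$-curve} is a unit-speed curve $\gamma$ in $M$ whose geodesic curvature equals $f\circ\gamma$. The tangent lifts of the $f$-curves are the characteristics of an odd-symplectic form $\Omega_{g,f}$ on the unit tangent bundle. Up to parametrisation, the trajectories of energy $k$ of a charge in the magnetic field $f$ are the $\lambda f$-curves with $\lambda=1/\sqrt{2k}$. We call a closed curve \textbf{prime} if it is not an iterate of a shorter one, and we count closed curves up to time shift.

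\subsubsection*{Close to a Zoll form}
If $g$ has constant curvature and $f$ is a large constant, then $\Omega_{g,f}$ is Zoll: its characteristics are the fibres of a circle bundle. Benedetti and Kang \cite{BK19} proposed a local inequality between the volume of an odd-symplectic form near a Zoll one and the actions of its closed characteristics. They proved it in dimension three and applied it to magnetic flows in \cite{BK19b}; for higher dimensions see \cite{AB23,San25}. The closed characteristics in this theory are supplied by a perturbation argument of Ginzburg \cite{Gin87}, which also gives closed $\lambda f$-curves for all large $\lambda$.

\subsubsection*{Far from a Zoll form}
Outside the perturbative regime the first question is whether there is any closed characteristic at all. The answer can be negative. If $g$ is hyperbolic and $f\equiv1$, the $f$-curves are the horocycles, and none of them is closed \cite{Gin96}. On the sphere no such example is expected.

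\begin{con}[Arnold {\cite[Problem 1981-9]{Arn04}}]\label{con:arnold}
For every Riemannian metric on $S^2$ and every $\lambda>0$ there are at least two prime closed curves with constant geodesic curvature $\lambda$.
\end{con}

The existence of one such curve is already a well-known problem, which goes back to Novikov \cite{Nov82}. Schneider found two prime closed $f$-curves, for every positive $f$, on spheres with non-negative Gaussian curvature \cite{Sch12}; see also \cite{Sch11,RS20}. For an arbitrary metric, the best results known to us give one closed $\lambda f$-curve for \emph{almost every} $\lambda$. On the sphere this is due to Asselle and Benedetti \cite{AB16}, and for constant $f$ also to Cheng and Zhou \cite{CZ21}. These proofs rest on Struwe's monotonicity argument, which bounds the length of a min-max sequence only at the points where a certain monotone function of $\lambda$ is differentiable.

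When $M$ has genus at least two, the two-form $f\,\mathrm d\area$ has bounded primitives on the universal cover. We write $1/\lambda_M$ for the infimum of their supremum norms, so that $\lambda_M$ corresponds to the Ma\~n\'e critical energy. For $M=S^2$ we set $\lambda_M:=0$. We will use the following theorem of Merry, which extends work of Contreras \cite{Con06}.

\begin{thm}\cite[Theorem 1.1]{Mer10}\label{t:merry}
Let $M$ have genus at least two. For every $\lambda\in(0,\lambda_M)$ there is a closed $\lambda f$-curve in each non-trivial free-homotopy class. For almost every $\lambda>\lambda_M$ there is a contractible closed $\lambda f$-curve.
\end{thm}

\subsection{A single critical value}
We will replace the exceptional set of measure zero by one number, which has a geometric definition.

\begin{dfn}
An \textbf{immersed domain} is a connected oriented compact surface $N$ with non-empty smooth boundary, together with an orientation-preserving immersion $F:N\to M$. We pull back $g$ and $f$ to $N$ and write $\kappa$ for the geodesic curvature of $\partial N$ with respect to the inner normal. An immersed annulus $A$ is a \textbf{band} if no closed geodesic of $A$ is contractible in $A$. We set
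\[
\lambda_B:=\sup\big\{\lambda>0\ \big|\ \text{there is a band with }\kappa>\lambda f\text{ along its boundary}\big\},
\]
with $\sup\varnothing:=0$. The \textbf{critical value} of $(g,f)$ is
\[
\lambda_*=\lambda_*(g,f):=\max\{\lambda_B,\lambda_M\}.
\]
\end{dfn}

\begin{thm}\label{t:main}
Suppose that $\chi(M)\neq0$. Then $\lambda_*$ is finite and the following statements hold.
\begin{enumerate}[(i)]
\item For every $\lambda\in(0,\lambda_*)$ there are at least two prime closed $\lambda f$-curves.
\item For every $\lambda>\lambda_*$ there is a prime closed $\lambda f$-curve bounding an immersed disc. If $M=S^2$, there are at least two such curves.
\end{enumerate}
\end{thm}

Taking $f\equiv 1$ we obtain Conjecture \ref{con:arnold} up to one value of the curvature.

\begin{cor}\label{c:arnold}
Let $g$ be any Riemannian metric on $S^2$. For every $\lambda>0$, with at most one exception, there are at least two prime closed curves with constant geodesic curvature $\lambda$.\qed
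\end{cor}

\begin{cor}\label{c:energy}
On a closed oriented Riemannian surface other than the torus, the flow of a nowhere vanishing magnetic field has at most one positive energy level without periodic orbits.\qed
\end{cor}

Corollary \ref{c:energy} is sharp in every genus at least two, because of the horocycle flow. On the sphere the critical value can be estimated, and it often vanishes.

\begin{cor}\label{c:noexception}
Let $M=S^2$. If the Gaussian curvature is at least $-a^2$, with $a\geq0$, then $\lambda_*\leq a/\min f$. If no closed geodesic of $g$ is a local minimiser of the length, then $\lambda_*=0$. In the latter case every positive $f$ has two prime closed $f$-curves, and Conjecture \ref{con:arnold} holds for $g$ and all $\lambda>0$.
\end{cor}

The case $a=0$ is the theorem of Schneider mentioned above.

\begin{rmk}
On the sphere $\lambda_*(g,f)$ is non-increasing and homogeneous of degree $-1$ in $f$, and therefore continuous in the $C^0$-topology. Hence, for a fixed metric, the positive functions $f$ with fewer than two prime closed $f$-curves lie in the closed nowhere dense set $\{\lambda_*(g,\cdot)=1\}$.
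\end{rmk}

\begin{rmk}
We do not know what happens on the sphere at $\lambda=\lambda_*$, so Conjecture \ref{con:arnold} remains open at this value. The curves we find are immersed and need not be embedded. The torus is excluded because the index used in the proof of (ii) equals $\chi(M)$.
\end{rmk}

\subsubsection*{The idea of the proof}
For (ii) we deform $\Omega_{g,\lambda f}$ to a Zoll form and follow the closed orbits which bound immersed discs. A degree theory for such orbits, and the use of the index bound for area-preserving maps to obtain a second orbit, are due to Schneider \cite{Sch11,Sch12}; see also Rosenberg and Smith \cite{RS20}. There the length is bounded by the Gauss--Bonnet formula, which requires an assumption on the curvature.

Our main point is a length bound which needs no such assumption. The discs we follow never contain a closed curve of small curvature, and this bounds their inradius. A long disc then has many short cross-cuts. Gluing two of them which are almost identical produces a band, and this is impossible when $\lambda>\lambda_*$. On the other hand, a band with $\kappa>\lambda f$ is a barrier for the field $\lambda f$ and for \emph{all weaker fields at once}. Inside it we find closed orbits by minimisation, in the spirit of Taimanov's method of films \cite{Tai92}. This leads to (i).

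\subsection{Structure of the paper}
\begin{itemize}
\item Section \ref{s:convex} collects elementary facts about immersed domains with convex boundary.
\item In Section \ref{s:below} we show that a band yields two distinct closed orbits.
\item Section \ref{s:above} contains the length bound, Proposition \ref{p:length}.
\item In Section \ref{s:zoll} we carry out the deformation to a Zoll form and prove Theorem \ref{t:main} and Corollary \ref{c:noexception}.
\end{itemize}

\subsection*{Notations}
All objects are smooth unless stated otherwise, and $K$ is the Gaussian curvature. The geodesic curvature of an oriented curve is taken with respect to its left normal, and boundaries are oriented so that the domain lies on their left. Distances in an immersed domain are intrinsic. If $\kappa>0$ along the boundary, the domain is locally convex, so that shortest paths and shortest non-contractible loops in it are geodesics. The same is true if the boundary has convex corners.

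\section{Immersed domains with convex boundary}\label{s:convex}
\subsection{Collars}
Let $(N,F)$ be an immersed domain and let $\nu$ be the inner unit normal along $\partial N$. The parallel curves $x\mapsto\exp_{F(x)}(r\,\mathrm dF\nu(x))$ have curvature $\kappa_r$ and speed $j_r$. As long as $j_r>0$, there holds
\begin{equation}\label{e:riccati}
\partial_r\kappa_r=\kappa_r^2+K,\qquad \partial_rj_r=-\kappa_rj_r,\qquad j_0=1.
\end{equation}

\begin{lem}\label{l:collar}
Given $0<b_0<b_1$, there are $\epsilon,C>0$ such that the following holds for every immersed domain $N$ with $b_0\leq\kappa\leq b_1$.
\begin{enumerate}[(i)]
\item For $|r|\leq\epsilon$ we have $\frac12\leq j_r\leq2$, $\kappa_r>0$ and $|\kappa_r-\kappa|\leq C|r|$.
\item The normal exponential map $\partial N\times[0,\epsilon]\to N$ is a well-defined embedding, and on its image $r$ is the distance from $\partial N$.
\end{enumerate}
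The constants can be chosen uniformly along a compact path of metrics.
\end{lem}

\begin{proof}
By \eqref{e:riccati}, item (i) holds for $|r|\leq\epsilon_0$ with a uniform $\epsilon_0$. Let $t$ be the supremum of the numbers $t'\leq\epsilon_0$ such that the normal exponential map is defined and injective on $\partial N\times[0,t']$. It suffices to show that $t=\epsilon_0$.

Otherwise two distinct points of $\partial N\times[0,t]$ have the same image $z$. The map is a local diffeomorphism and is injective on $\partial N\times[0,t)$, so both points have $r=t$. They give two smooth functions $r_1,r_2$ near $z$, with unit gradients, such that $r_1(z)=r_2(z)=t$ and $\max\{r_1,r_2\}\geq t$ near $z$. Hence their gradients at $z$ are opposite. Along the geodesic through $z$ orthogonal to these gradients, both functions have vanishing first derivative at $z$. Their second derivatives at $z$ are negative, because the parallel curves have positive curvature. This contradicts $\max\{r_1,r_2\}\geq t$.
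\end{proof}

We write $N^+$ for the open surface obtained by attaching the outer collar $\partial N\times(-\epsilon,0]$ to $N$. The immersion $F$ extends to $N^+$ by the exponential map, and $r:N^+\to(-\epsilon,\infty)$ denotes the signed distance from $\partial N$. The retraction $N^+\to N$ along the normal geodesics and the projection $\{|r|<\epsilon\}\to\partial N$ increase lengths by a factor of at most two. The lemma also gives a uniform $\rho>0$ with the following property:
\begin{equation}\label{e:balls}
\parbox{0.85\textwidth}{for every $z\in N$, the immersion $F$ maps the $\rho$-ball about $z$ in $N^+$ diffeomorphically onto the $\rho$-ball about $F(z)$; if $z\in\partial N$, the former ball meets $\partial N$ in a single arc.}
\end{equation}
In particular, every path in $M$ which is uniformly close to the projection of a path in $N$ lifts to a nearby path in $N^+$.

The next lemma is the Gauss--Bonnet estimate which is available when the boundary curvature is large.

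\begin{lem}\label{l:large}
Suppose that $K\geq-a^2$, and let $N$ be an immersed domain with $\kappa\geq b>a\geq0$. Then
\[
\Big(b-\frac{a^2}{b}\Big)\,\len(\partial N)\leq2\pi\chi(N).
\]
If $b^2\geq2a^2$, every point of $N$ is at distance at most $2/b$ from $\partial N$.
\end{lem}

\begin{proof}
Every point of $N$ is reached by a shortest geodesic from $\partial N$, and $j_r>0$ along this geodesic, except possibly at its end. By \eqref{e:riccati} we have $\kappa_r\geq b$ and $j_r\leq e^{-br}$ there. Thus $\area(N)\leq\len(\partial N)/b$, and the Gauss--Bonnet formula gives the inequality. If $b^2\geq2a^2$, then $\partial_r\kappa_r\geq\kappa_r^2/2$, so that $\kappa_r$ blows up at some $r\leq2/b$.
\end{proof}

Since an annulus has zero Euler characteristic, we deduce that
\begin{equation}\label{e:finite}
K\geq-a^2\quad\Longrightarrow\quad\lambda_B\leq a/\min f.
\end{equation}

\subsection{Fillings}
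\begin{dfn}
A \textbf{filling} of a closed immersed curve $\gamma:\R/T\Z\to M$ is an immersed disc $(D,F)$ with an orientation-preserving identification $\partial D\cong\R/T\Z$ such that $F|_{\partial D}=\gamma$. Two fillings are identified if they differ by a diffeomorphism which respects the immersions and the identifications of the boundary.
\end{dfn}

We will use the following observation twice. Let $F:N\to M$ be an immersion of a connected surface and let $\sigma:N\to N$ be continuous. Then
\begin{equation}\label{e:rigid}
F\circ\sigma=F\ \text{ and }\ \mathrm{Fix}\,\sigma\neq\varnothing\quad\Longrightarrow\quad\sigma=\mathrm{id}.
\end{equation}
Indeed, $\mathrm{Fix}\,\sigma$ is closed, and it is open because $F$ is locally injective.

\begin{lem}\label{l:fillings}
Let $\gamma$ be a closed immersed curve with positive geodesic curvature.
\begin{enumerate}[(i)]
\item If $\gamma$ has exactly one filling, then $\gamma$ is prime.
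\item Let $\gamma'$ be sufficiently $C^2$-close to $\gamma$, after a linear reparametrisation. Then there is a bijection $D\mapsto D'$ from the fillings of $\gamma$ to those of $\gamma'$. Here $D'\subset D^+$ is bounded by the graph of a function on $\partial D$, which does not depend on $D$ and tends to zero as $\gamma'\to\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $\gamma$ is invariant under a non-trivial shift of $\R/T\Z$. Composing the boundary identification of the filling $D$ with this shift gives another filling. By uniqueness, the shift extends to a diffeomorphism $\sigma$ of $D$ with $F\circ\sigma=F$. It has a fixed point by Brouwer's theorem, which contradicts \eqref{e:rigid}.

For (ii), write $\gamma'$, up to reparametrisation, as the normal graph over $\gamma$ of a $C^1$-small function. For every filling $D$ of $\gamma$, this graph is an embedded curve in the collar of $D^+$ and bounds a filling $D'$ of $\gamma'$. By Lemma \ref{l:collar}, all fillings of all curves $C^2$-close to $\gamma$ have collars of the same width. So the same construction takes the fillings of $\gamma'$ to fillings of $\gamma$, and the two constructions are inverse to each other.
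\end{proof}

\section{Closed orbits in a band}\label{s:below}
In this section $\lambda>0$ is fixed.

\subsection{Minimising the action}
\begin{lem}\label{l:min}
Let $A$ be an immersed annulus with boundary components $\partial_1$ and $\partial_2$. Suppose that $\kappa>\lambda f$ on $\partial_1$ and $\kappa>0$ on $\partial_2$. Then there is an annulus $A'\subset A$ bounded by $\partial_2$ and by an embedded curve in the interior of $A$, along which $A'$ has $\kappa=\lambda f$.
\end{lem}

\begin{proof}
Let $r_i$ be the distance from $\partial_i$. Choose $\delta>0$ so small that the sets $\{r_i\leq2\delta\}$ are disjoint collars, with $-\Delta r_1>\lambda f$ on the first and $-\Delta r_2>0$ on the second. This is possible since $-\Delta r_i$ is the curvature of the parallel curves. We minimise
\[
\mathcal A(E):=\Per(E)-\lambda\int_Ef
\]
among the sets $E$ of finite perimeter with $\{r_2<\delta\}\subset E\subset\{r_1>\delta\}$. Here the perimeter is taken in the interior of $A$, and inclusions are meant up to null sets. A minimiser $E$ exists by compactness and lower semicontinuity.

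For almost every $t\in(\delta,2\delta)$, the divergence theorem for $-\nabla r_1$ on $E\cap\{r_1<t\}$ yields
\[
\Per\big(E\cap\{r_1>t\}\big)\leq\Per(E)-\int_{E\cap\{r_1<t\}}(-\Delta r_1).
\]
As $-\Delta r_1>\lambda f$, minimality forces $E\subset\{r_1\geq2\delta\}$. The same inequality for $r_2$ and the complement of $E$ shows that $\{r_2\leq2\delta\}\subset E$. Hence the boundary of $E$ stays away from the constraints, and $E$ minimises $\mathcal A$ locally near each of its boundary points.

On a surface, the boundary of a local minimiser of $\mathcal A$ is a smooth embedded curve with $\kappa=\lambda f$; this is the standard regularity theorem, see \cite[Part III]{Mag12} and \cite{Mor03}. The component of $E$ adjacent to $\partial_2$ has exactly one further boundary curve which is essential in $A$. We let $A'$ be the annulus between this curve and $\partial_2$.
\end{proof}

\subsection{Two distinct orbits}
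Applying Lemma \ref{l:min} to both sides of a band gives an annulus bounded by two closed $\lambda f$-curves. Since the annulus is only immersed, they could be iterates of the same curve in $M$. The absence of contractible closed geodesics allows us to deal with this.

\begin{prp}\label{p:two}
If there is a band with $\kappa>\lambda f$, then there are at least two prime closed $\lambda f$-curves.
\end{prp}

\begin{proof}
Let $\mathcal B$ be the set of bands with $\kappa=\lambda f$ on both boundary components. An essential subannulus of a band is a band, so $\mathcal B$ is non-empty by two applications of Lemma \ref{l:min}. In particular there is a prime closed $\lambda f$-curve $\gamma$. Suppose, by contradiction, that it is the only one. Then all boundary components of all elements of $\mathcal B$ are mapped to iterates of $\gamma$. We call the distance between the two boundary components of an annulus its \emph{width}.
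\medskip

\noindent\underline{Step 1}. \textit{The width attains its infimum $w$ on $\mathcal B$.}
\medskip

Let $A_n$ be a minimising sequence, and let $c_n$ be a geodesic in $A_n$ realising the width. Its projection to $M$ runs from $\gamma(t_n)$ to $\gamma(s_n)$, where $t_n$ and $s_n$ are the parameters of its end-points on $\partial A_n$, taken modulo the period of $\gamma$. After passing to a subsequence, $t_n\to t$, $s_n\to s$, and the projections converge to a geodesic of length $w$ from $\gamma(t)$ to $\gamma(s)$. By \eqref{e:balls}, for large $n$ this geodesic lifts to a path in $A_n^+$ joining the two components of $\partial A_n$. So $A_n$ has width $w$.

We fix $(A,F)\in\mathcal B$ of width $w$. We parametrise its boundary components $\partial_1,\partial_2$ by periodic maps $\gamma_1,\gamma_2:\R\to A$ with $F\circ\gamma_1=\gamma=F\circ\gamma_2$. Let $X$ be the connected component of
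\[
\big\{(z_1,z_2)\in A\times A\ \big|\ F(z_1)=F(z_2)\big\}
\]
containing the closed curve $\alpha:=(\gamma_1,\gamma_2)$. Let $p_1,p_2:X\to A$ be the two projections.
\medskip

\noindent\underline{Step 2}. \textit{The space $X$ is an annulus, possibly with convex corners, and has no contractible closed geodesic.}
\medskip

Locally, $F\circ p_1$ identifies $X$ with an open subset of $M$, or with the region to the left of a $\lambda f$-curve, or with the intersection of two such regions. In the last case there are three possibilities. If the two curves are transverse, we get a convex corner. If they are tangent with the same orientation, they coincide. If they are tangent with opposite orientations, the intersection is an isolated point by strict convexity, and this cannot occur in $X$. Thus $X$ is a compact oriented locally convex surface, whose boundary consists of arcs with $\kappa=\lambda f$ and of convex corners. The maps $p_i$ are isometric immersions, and $\alpha$ is a smooth boundary component.

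Every non-trivial free-homotopy class of $X$ contains a closed geodesic. Its image under $p_1$ is not contractible, because $A$ is a band. Hence $p_1$ is injective on fundamental groups. Since $p_1(\alpha)$ is essential, the fundamental group of $X$ is infinite cyclic and $X$ is an annulus. A contractible closed geodesic of $X$ would project to one of $A$. This completes the step. We denote by $\beta$ the second boundary component of $X$.
\medskip

\noindent\underline{Step 3}. \textit{The curve $\beta$ is smooth, $p_1(\beta)=\partial_2$ and $p_2(\beta)=\partial_1$.}
\medskip

Let $c:[0,w]\to A$ be a shortest geodesic from $\partial_1$ to $\partial_2$. We lift it through $p_1$, starting on $\alpha$, until it meets $\partial X$ again. This happens at some time $s\in(0,w]$. The end-point lies on $\beta$, since $c(s)\notin\partial_1=p_1(\alpha)$. So $X$ has width at most $s\leq w$.

Suppose that $\beta$ has a corner. Under a normal variation $\varphi$ towards the inside, the quantity $\kappa-\lambda f$ on an arc of $\beta$ changes to first order by $\varphi''+Q\varphi$, for a bounded function $Q$. This is positive for $\varphi(u)=e^{ku}$, where $u$ is the arc length and $k$ is large. We move each arc slightly inwards in this way. The corners persist and remain convex, and we round them off. We obtain a smooth annulus in $X$ bounded by $\alpha$ and by a curve with $\kappa>\lambda f$. Lemma \ref{l:min} then gives an element of $\mathcal B$ bounded by $\alpha$ and by a curve in the interior of $X$. Its width is smaller than $w$, which is impossible.

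Thus $\beta$ is smooth, $X\in\mathcal B$, and therefore $s=w$. It follows that the $\lambda f$-curve $p_1(\beta)$ touches $\partial_2$ at $c(w)$. The two curves have the same orientation there, because $p_1(X)\subset A$ lies on the left of both. Hence $p_1(\beta)=\partial_2$. Exchanging the roles of the indices, we get $p_2(\beta)=\partial_1$.
\medskip

\noindent\underline{Step 4}. \textit{End of the proof.}
\medskip

Both $p_1$ and $p_2$ map boundary to boundary, so they are covering maps. They lift to diffeomorphisms $\widetilde p_1,\widetilde p_2$ between the universal covers. The map $\sigma:=\widetilde p_2\circ\widetilde p_1^{\,-1}$ of the strip $\widetilde A$ preserves the immersion into $M$, and hence the orientation. It exchanges the two boundary lines, and so it also exchanges the two ends. Therefore $\sigma$ extends to a homeomorphism of the closed disc obtained by adding the two ends, with no fixed point on the boundary. By Brouwer's theorem it has a fixed point in $\widetilde A$. This contradicts \eqref{e:rigid}.
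\end{proof}

\section{A length bound above the critical value}\label{s:above}
From now on we assume that $\chi(M)\neq0$. In this section we fix numbers
\[
\lambda_*<\lambda'<\lambda_0<\lambda_1.
\]

\subsection{Thin discs}
\begin{dfn}
A smooth closed immersed curve is \textbf{gentle} if its geodesic curvature satisfies $|\kappa|\leq\lambda'f$. An immersed disc is \textbf{thin} if it contains no gentle closed curve.
\end{dfn}

\begin{lem}\label{l:thin}
There are constants $R\geq\epsilon>0$ with the following properties.
\begin{enumerate}[(i)]
\item Every point of a thin disc is at distance at most $R$ from its boundary.
\item Let $D$ be an immersed disc with $\kappa=\lambda f$ for some $\lambda\in[\lambda_0,\lambda_1]$. Then Lemma \ref{l:collar} applies to $D$ with this $\epsilon$, and every gentle closed curve in $D^+$ is contained in $\{r\geq\epsilon\}$.
\end{enumerate}
\end{lem}

\begin{proof}
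There is a contractible gentle closed curve $\Gamma$ in $M$. On the sphere we take a closed geodesic. In higher genus we use Theorem \ref{t:merry} and the inequality $\lambda'>\lambda_M$. Let $u$ be a smooth map from the unit disc to $M$ with boundary values $\Gamma$. Let $R$ be the sum of the diameter of $M$ and of the maximal length of the image of a radius under $u$. If a point $z$ of an immersed disc $(D,F)$ is at distance greater than $R$ from $\partial D$, then every path of length at most $R$ starting at $F(z)$ lifts to a path starting at $z$. We lift a shortest path from $F(z)$ to $u(0)$ and then the images of all radii. This gives a continuous lift of $u$, and hence a closed lift of $\Gamma$. Item (i) follows.

Since $\lambda_0>\lambda'$, Lemma \ref{l:collar}.(i) allows us to choose $\epsilon\leq R$ so small that the parallel curves satisfy $\kappa_r>\lambda'f$ for $|r|\leq\epsilon$. Suppose that the minimum of $r$ along a closed curve in $D^+$ is smaller than $\epsilon$. At a minimum point the curve is tangent to a parallel curve from the inside. So it has $|\kappa|\geq\kappa_r>\lambda'f$ there and is not gentle.
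\end{proof}

\subsection{From long discs to bands}
\begin{prp}\label{p:length}
There is $L>0$ such that every thin disc with $\kappa=\lambda f$, for some $\lambda\in[\lambda_0,\lambda_1]$, has boundary of length at most $L$.
\end{prp}

\begin{proof}
Suppose that $(D_n,F_n)$ are thin discs with $\kappa=\mu_nf$, where $\mu_n\to\mu$ in $[\lambda_0,\lambda_1]$, and with $\len(\partial D_n)\to\infty$. We will construct a band with $\kappa>\lambda'f$. This contradicts $\lambda'>\lambda_B$.
\medskip

\noindent\underline{Step 1}. \textit{The disc $D_n$ has many short cross-cuts.}
\medskip

By Lemma \ref{l:collar}, the area of $D_n$ tends to infinity. Any two points of $D_n$ are joined by a minimising geodesic, so Bishop's comparison theorem bounds the area in terms of the diameter. Hence the diameter tends to infinity as well. By Lemma \ref{l:thin}.(i), there are points $p,q\in\partial D_n$, depending on $n$, with $\dist(p,q)\to\infty$. Let $\partial_+$ be the oriented boundary arc from $p$ to $q$, and let $\partial_-$ be the other arc.

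Let $j\geq1$ be an integer with $10R(j+1)\leq\dist(p,q)$. Take a smooth function within $R/2$ of $\dist(p,\cdot)$. Consider a level set, at a value within $R/2$ of $10Rj$, which is regular and transverse to $\partial D_n$. It meets $\partial_+$ in an odd number of points, so it contains an arc from $\partial_+$ to $\partial_-$. Each point of this arc is within distance $R$ of $\partial_+$ or of $\partial_-$. By connectedness, one of them is within distance $R$ of both. We obtain a minimising geodesic
\[
c_j:[0,\ell_j]\to D_n,\qquad c_j(0)\in\partial_+,\quad c_j(\ell_j)\in\partial_-,\quad\ell_j\leq2R,
\]
along which $|\dist(p,\cdot)-10Rj|\leq3R$. These geodesics are at distance at least $4R$ from each other and at least $7R$ from $p$ and $q$. Their number tends to infinity with $n$.

Every path in $\partial D_n$ joining the ends of $c_j$ passes through $p$ or $q$, and so has length at least $14R$. Therefore $c_j$ is not contained in the collar $\{r<\epsilon\}$, since otherwise its projection to $\partial D_n$ would have length at most $4R$. The function $r\circ c_j$ is concave wherever it is smaller than $\epsilon$, because the parallel curves have positive curvature. It follows that
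\begin{equation}\label{e:transverse}
\ell_j\geq2\epsilon,\qquad r\big(c_j(s)\big)\geq\frac{\epsilon}{2R}\min\{s,\ell_j-s\},\quad\forall\,s\in[0,\ell_j].
\end{equation}

\noindent\underline{Step 2}. \textit{Many cross-cuts have a common chart.}
\medskip

To $c_j$ we associate its length and the images under $\mathrm dF_n$ of three unit vectors: its initial velocity and the tangent vectors of $\partial D_n$ at its two ends. These data range in a compact space. After passing to a subsequence, we find sets $J_n$ of indices, with $|J_n|\to\infty$, such that the data of all $c_j$ with $j\in J_n$ converge uniformly to one limit. The limit determines a geodesic $c:[0,\ell]\to M$ and two $\mu f$-curves through its ends. They are transverse to $c$ by \eqref{e:transverse}.

We extend $c$ slightly, let $e$ be its right unit normal, and introduce Fermi coordinates
\[
\Phi:B:=[-\delta,\delta]\times[-\eta,\ell+\eta]\to M,\qquad\Phi(t,s):=\exp_{c(s)}\big(t\,e(s)\big).
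\]
We first choose $\eta$ small compared with $\epsilon$, with the constant $\rho$ of \eqref{e:balls} and with the injectivity radius of $M$. Then we choose $\delta$ small compared with $\epsilon\eta/R$. The map $\Phi$ is an orientation-preserving immersion. Near $(0,0)$ and $(0,\ell)$ the two limit curves are graphs $s=a(t)$ and $s=b(t)$ over $[-\delta,\delta]$.

For large $n$ and $j\in J_n$, property \eqref{e:balls} lets us lift $\Phi$ along $c_j$ to a map
\[
\iota_j:B\to\{r>-\epsilon/2\}\subset D_n^+,\qquad F_n\circ\iota_j=\Phi.
\]
This map is an embedding. Indeed, if $\iota_j(t,s)=\iota_j(t',s')$, then $|s-s'|$ is at most a fixed multiple of $\eta$, since $c_j$ is minimising; and $\Phi$ is injective on sets of this size. By \eqref{e:transverse}, the part $\eta\leq s\leq\ell-\eta$ of $B$ is mapped into the interior of $D_n$. By \eqref{e:balls}, each of the two remaining parts meets $\iota_j^{-1}(\partial D_n)$ in one arc. Thus
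\[
\iota_j^{-1}(D_n)=\big\{(t,s)\in B\ \big|\ a_j(t)\leq s\leq b_j(t)\big\}.
\]
The graphs of $a_j$ and $b_j$ are $\mu_nf$-curves with converging initial data. So $a_j\to a$ and $b_j\to b$ in $C^2$ as $n\to\infty$, uniformly in $j\in J_n$.

The sets $\iota_j(B)$ are pairwise disjoint. Each of them separates $p$ from $q$ in $D_n$, with $q$ on the side $t>0$. We order $J_n$ according to their position from $p$ to $q$. We call $\iota_j(\{t=0\})$ the \emph{$j$-th seam}.
\medskip

\noindent\underline{Step 3}. \textit{For large $n$, every pair $i<j$ in $J_n$ yields an immersed annulus $A_{ij}$ with $\kappa>\lambda'f$.}
\medskip

Fix a function $\psi:[-\delta,\delta]\to[0,1]$ which vanishes near $-\delta$ and equals one near $\delta$. Set
\[
W_{ij}:=\big\{(t,s)\in B\ \big|\ \psi a_i+(1-\psi)a_j\leq s\leq\psi b_i+(1-\psi)b_j\big\}.
\]
Take the part of $D_n$ between the arcs $\iota_i(\{t=\delta\})$ and $\iota_j(\{t=-\delta\})$. We glue $W_{ij}$ to it, by $\iota_i$ along $t=\delta$ and by $\iota_j$ along $t=-\delta$. The result is a smooth annulus $A_{ij}$, on which $F_n$ and $\Phi$ define an orientation-preserving immersion. Outside $W_{ij}$ its boundary has $\kappa=\mu_nf$. Inside $W_{ij}$ the difference $\kappa-\mu f$ tends to zero as $n\to\infty$, uniformly in $i$ and $j$. As $\mu>\lambda'$, the claim follows.

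Let $Q_{ij}$ be the rectangle obtained by cutting $A_{ij}$ along $\{t=0\}$. It embeds isometrically into $\{r>-\epsilon/2\}\subset D_n^+$, by $\iota_i$ on the half $t\geq0$ of $W_{ij}$ and by $\iota_j$ on the half $t\leq0$. The two copies of the cut go to the $i$-th and to the $j$-th seam.
\medskip

\noindent\underline{Step 4}. \textit{For large $n$, one of the annuli $A_{ij}$ is a band.}
\medskip

Through the maps $\iota_j$, the unit vectors based on any seam are identified with the points of one compact set, namely the set of unit vectors based on $\{t=0\}\subset B$. We partition this set into finitely many \emph{cells}, independently of $n$, and denote the set of cells by $\mathcal C$. A \emph{link} is a geodesic segment in $\{r>-\epsilon/2\}\subset D_n^+$ of length at least $\delta$ with both ends on seams. A \emph{chain} is a finite, cyclically ordered sequence of links, in which the final vector of each link and the initial vector of the next one are based on the same seam and lie in the same cell.

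If the cells are small enough, no chain exists. Indeed, on the last piece of length $\delta/2$ of each link we can interpolate between this link and the backward extension of the next one. This produces a smooth closed curve in $D_n^+$, whose curvature tends to zero with the size of the cells, uniformly in $n$ and in the chain. For small cells the curve is gentle. By Lemma \ref{l:thin}.(ii) it lies in $D_n$, which is impossible as $D_n$ is thin. We fix such a partition.

To a pair $i<j$ in $J_n$ we assign its \emph{type} $\Theta\subset(\{0,1\}\times\mathcal C)^2$. We let $0$ stand for the $i$-th seam and $1$ for the $j$-th seam. Then $((x,C),(y,C'))$ belongs to $\Theta$ if there is a link which starts on the seam $x$ with a vector in $C$ and ends on the seam $y$ with a vector in $C'$. Every subset $\Theta$ of $(\{0,1\}\times\mathcal C)^2$ defines a directed graph $G_\Theta$ with vertex set $\Z\times\mathcal C$ and arrows
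\[
(k+x,C)\longrightarrow(k+y,C'),\qquad k\in\Z,\quad\big((x,C),(y,C')\big)\in\Theta.
\]
There are finitely many such graphs, and they are invariant under translation. Hence there is an integer $m$ such that every $G_\Theta$ which has a directed cycle has one in $\{1,\dots,m\}\times\mathcal C$.

Since $|J_n|\to\infty$, Ramsey's theorem gives, for large $n$, indices $j_0<j_1<\dots<j_{m+1}$ in $J_n$ all of whose pairs have the same type $\Theta$. The graph $G_\Theta$ has no directed cycle. For otherwise it has one in $\{1,\dots,m\}\times\mathcal C$; realising each arrow with parameter $k$ by a link for the pair $(j_k,j_{k+1})$, we obtain a chain.

Suppose that $A_{j_0j_1}$ contains a contractible closed geodesic. It lifts to a closed geodesic in the universal cover, which is a bi-infinite row of copies of $Q_{j_0j_1}$. If the lift does not meet any cut, it gives a closed geodesic in $D_n^+$. This is excluded by Lemma \ref{l:thin}.(ii) and thinness. If it meets the cuts, it does so transversely, because the cuts are geodesics which reach the boundary transversely. Two consecutive crossings are separated by length at least $\delta$. Indeed, a shorter segment would stay in one lift of $W_{j_0j_1}$ and would meet the geodesic $\{t=0\}$ twice within the injectivity radius. Thus the lift splits into links for the pair $(j_0,j_1)$, and these form a directed cycle in $G_\Theta$. This contradiction shows that $A_{j_0j_1}$ is a band.
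\end{proof}

\section{Deformation to a Zoll form}\label{s:zoll}
\subsection{The Fuller index}
We recall the properties of the index from \cite{Ful67} that we need. Let $\{X_\tau\}_{\tau\in[0,1]}$ be a path of nowhere vanishing vector fields on a closed manifold $\Sigma$, with flows $\phi_\tau$, and set
\[
\Pi:=\big\{(\tau,v,T)\in[0,1]\times\Sigma\times(0,\infty)\ \big|\ \phi_\tau^T(v)=v\big\}.
\]
Let $\mathcal P\subset\Pi$ be compact and open in $\Pi$. Then each slice $\mathcal P_\tau$ has an index $I(\mathcal P_\tau)\in\mathbb Q$ with the following properties.
\begin{enumerate}[(F1)]
\item The index does not depend on $\tau$.
\item If $\mathcal P_\tau$ consists of finitely many orbits, each taken with its minimal period, then $I(\mathcal P_\tau)$ is the sum of the fixed-point indices of their Poincar\'e maps. In particular $I(\varnothing)=0$.
\item If $\phi_\tau$ is a free circle action of period $T$ on a three-manifold $\Sigma$ and $\mathcal P_\tau=\Sigma\times\{T\}$, then $I(\mathcal P_\tau)$ is the Euler characteristic of the orbit space.
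\end{enumerate}
We also use a theorem of Simon \cite{Sim74}: an isolated fixed point of a smooth local diffeomorphism of a surface which preserves an area form has index at most one.

\subsection{Proof of the main results}
\subsubsection*{Proof of Theorem \ref{t:main}}
The number $\lambda_B$ is finite by \eqref{e:finite}. The number $\lambda_M$ is finite by Stokes' Theorem on a small disc. Hence $\lambda_*$ is finite.

Let $0<\lambda<\lambda_*$. If $\lambda<\lambda_B$, there is a band with $\kappa>\lambda f$ and we apply Proposition \ref{p:two}. If $\lambda<\lambda_M$, then $M$ has genus at least two and Theorem \ref{t:merry} gives infinitely many prime closed $\lambda f$-curves. This proves (i).

For (ii), let $\lambda_0>\lambda_*$ and fix $\lambda'\in(\lambda_*,\lambda_0)$. The words gentle and thin will always refer to the original metric $g$ and to $\lambda'f$. Choose a path $(g_\tau,f_\tau)$, $\tau\in[\frac12,1]$, of metrics and positive functions, which starts at $(g,f)$ and ends at a metric of constant curvature and at the function $1$. By Lemma \ref{l:large}, every immersed disc whose boundary has $g_\tau$-curvature $\lambda_1f_\tau$ has boundary length and diameter $O(1/\lambda_1)$ as $\lambda_1\to\infty$, uniformly in $\tau$. A closed curve contained in a small ball has large curvature somewhere. So we can fix $\lambda_1>\lambda_0$ so large that all these discs are thin, and that the curves of curvature $\lambda_1$ for $g_1$ are small embedded circles.

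For $\tau\in[\frac12,1]$ we set $h_\tau:=\lambda_1f_\tau$. For $\tau\in[0,\frac12]$ we set $g_\tau:=g$ and $h_\tau:=\lambda(\tau)f$, where $\lambda(\tau)$ runs through $[\lambda_0,\lambda_1]$ from $\lambda_0$ to $\lambda_1$. We identify the unit tangent bundles of all $g_\tau$ with the bundle $\Sigma$ of oriented tangent lines of $M$. Let $X_\tau$ be the vector field on $\Sigma$ whose orbits are the tangent lifts of the $h_\tau$-curves of $g_\tau$. A point $(\tau,v,T)\in\Pi$ then corresponds to a closed curve $\gamma:\R/T\Z\to M$. We define
\[
\mathcal P:=\big\{(\tau,v,T)\in\Pi\ \big|\ \gamma\text{ has exactly one filling, and this filling is thin}\big\}.
\]

We claim that $\mathcal P$ is open and closed in $\Pi$. By Lemma \ref{l:fillings}.(ii), applied with the metric $g_\tau$, the fillings at a point $(\tau,v,T)\in\Pi$ are in bijection with the fillings at all nearby points of $\Pi$. It remains to see that this bijection $D\mapsto D'$ preserves thinness in both directions. If $\tau>\frac12$, all the fillings involved are thin. If $\tau\leq\frac12$, then
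\[
\{r\geq\epsilon\}\subset D'\subset D^+
\]
for all nearby points. By Lemma \ref{l:thin}.(ii), the discs $D$ and $D'$ contain the same gentle closed curves. This proves the claim.

The period $T$ is bounded away from zero on $\Pi$, since the vector fields do not vanish. It is bounded from above on $\mathcal P$, by Proposition \ref{p:length} for $\tau\leq\frac12$ and by Lemma \ref{l:large} for $\tau\geq\frac12$. Thus $\mathcal P$ is compact. By Lemma \ref{l:fillings}.(i), all its orbits are taken with their minimal period.

At $\tau=1$ the flow is a free circle action, say of period $T_1$. Its orbit space is identified with $M$ by sending each circle to its centre. Such a circle, run through once, is filled by the small round disc $\Delta$ on its left, and it has no other filling. Indeed, let $(D,F)$ be a filling and let $U$ be the component of $F^{-1}(\mathrm{int}\,\Delta)$ adjacent to $\partial D$. The map $F:U\to\mathrm{int}\,\Delta$ is a proper local diffeomorphism, hence a diffeomorphism. It takes a collar of $\partial D$ onto a collar of $\partial\Delta$. So $U\cup\partial D$ is compact and open in $D$, and therefore equal to $D$. We conclude that $\mathcal P_1=\Sigma\times\{T_1\}$. By (F1) and (F3),
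\[
I(\mathcal P_0)=I(\mathcal P_1)=\chi(M)\neq0.
\]
By (F2), the set $\mathcal P_0$ is non-empty. Its elements are prime closed $\lambda_0f$-curves bounding immersed discs.

Finally, let $M=S^2$ and suppose that $\mathcal P_0$ consists of a single orbit. As $\mathcal P$ is open in $\Pi$, this orbit is an isolated fixed point of its Poincar\'e map. Its index is two by (F2). The Poincar\'e map preserves the area form induced by $\Omega_{g,\lambda_0f}$, and we get a contradiction with Simon's theorem.\qed

\subsubsection*{Proof of Corollary \ref{c:noexception}}
On the sphere $\lambda_*=\lambda_B$, so the first assertion is \eqref{e:finite}. If $\lambda_B>0$, there is an immersed annulus with $\kappa>0$. A shortest essential loop in it is a closed geodesic, which lies in the interior by strict convexity. Its projection to $M$ is a local minimiser of the length, because all nearby loops lift to essential loops in the annulus. This proves the second assertion. The last one follows from Theorem \ref{t:main}.(ii).\qed

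\end{document}
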